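\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title[Critical values and free rational curves]
{Critical values of superpotentials and\\ free rational curves in Fano manifolds}
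\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical values of the superpotential of a toric Fano manifold are
eigenvalues of quantum multiplication by $c_1$. We locate a distinguished
eigenvalue for an arbitrary Fano manifold. For every K\"ahler class there is an
eigenvalue whose Novikov valuation equals the pseudo-effective threshold of that
class. With complex coefficients there is an eigenvalue which is bounded below in
terms of the Harder--Narasimhan slopes of the Euler sequence. This bound is exact
for toric manifolds, and it proves Galkin's inequality $\kappa\geq \dim X+1$ for
all K-semistable Fano manifolds. Both results rest on the following theorem: the
classes of free rational curves span the whole cone of movable curves of a Fano
manifold. In particular the pseudo-effective cone of a Fano manifold is a
symplectic invariant.
\end{abstract}

\maketitle

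\section{Introduction}
Mirror symmetry assigns to a Fano manifold $X$ a function $W$, the superpotential,
whose critical points should account for the Fukaya category of $X$. For toric $X$
this can be seen directly. Cho and Oh \cite{CO} classified the holomorphic discs
with boundary on a torus fiber and obtained
$W=\sum_i T^{\ell_i}y^{v_i}$, with one term for each toric divisor $D_i$.
Cho \cite{C} showed that the Floer cohomology ring at a critical point is the
Clifford algebra of the Hessian. The critical value is the obstruction term $m_0$,
and it is an eigenvalue of quantum multiplication by $c_1(X)$.

Three things can be read off from this formula. First, the closed curves which are
assembled from the discs have the classes $\beta$ with all $D_i\cdot\beta\geq0$.
These span the cone of movable curves. Second, a critical point lies over the
deepest part of the moment polytope, where the smallest disc has area
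$\max_u\min_i\ell_i(u)$ \cite{FOOO}. This number is the time at which the minimal
model program of $X$ ends \cite{GW}, and it bounds the minimal area of every
aspherical spin Lagrangian \cite{Fa}. Third, $W$ has a unique positive critical
point, the conifold point \cite{G}. Its critical value $\kappa$ is the minimum of
$W$ on the positive orthant.

For a general Fano manifold no superpotential is known. What is always defined is
the quantum period, whose coefficients are the descendant Gromov--Witten
invariants $J_\beta$ of the point class \cite{CCGGK}. If $X$ contains a monotone
Lagrangian torus, these invariants compute the constant terms of the powers of its
disc potential, by a theorem of Tonkonog \cite{To}. In this paper we use the
quantum period to extend the three statements above to every Fano manifold $X$.
Write $n=\dim_\CC X$, and let $\rho$ be the Picard number.

We first show that \emph{the classes of free rational curves span the cone of
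movable curves of $X$} (Theorem \ref{cone}). This has been expected since Batyrev's
heuristics for Manin's conjecture; see \cite{LT,LR}. To our knowledge it was known
only in low dimension and for special families. The free classes are exactly those
with $J_\beta\neq0$. Hence genus zero Gromov--Witten theory determines the
pseudo-effective cone.

Then we show that for every K\"ahler class $\omega$, \emph{quantum multiplication
by $c_1(X)$ over the Novikov field has an eigenvalue of valuation exactly}
$$\tau(\omega)=\max\{t\in\RR:\ \omega+tK_X\ \text{is pseudo-effective}\}$$
(Theorem \ref{valuation}). For toric manifolds $\tau(\omega)=\max_u\min_i\ell_i(u)$.

Finally we estimate the analogue $\kappa$ of the conifold value. The part of the
toric discs is taken by the Harder--Narasimhan slopes $p_1,\dots,p_{n+\rho}$ of the
Euler bundle of $X$, and we prove
$$\kappa\ \geq\ \prod_i p_i^{-p_i}$$
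(Theorem \ref{entropy}). Galkin conjectured that the spectral radius of quantum
multiplication by $c_1(X)$ is at least $n+1$, with equality only for $\PP^n$
\cite{G}. This has been checked for various families, for example in
\cite{CH,ESSSW,Ke}, but Hu, Ke, Li and Su found toric counterexamples \cite{HKLS}.
We prove that \emph{the inequality holds for every K-semistable Fano manifold}, and
so for every K\"ahler--Einstein one, and that it is strict when $\rho\geq2$
(Theorem \ref{galkin}). We do not settle the case of equality when $\rho=1$. Nor do
we construct Lagrangian submanifolds which realize these eigenvalues.

All the proofs use one affine variety, the space of quasimaps $\PP^1\to X$ which
take a prescribed general value at $0$. Its equivariant volume is $J_\beta$. It also
contains the asymptotic cones of the spaces of based maps from curves of higher
genus. Passing to the asymptotic cone does not lower the dimension and does not
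move the base point. This gives a form of bend-and-break in which a single free
rational curve carries all but a bounded part of the class
(Proposition \ref{break}).

Several ingredients come from earlier work. The localization on the graph space is
Givental's \cite{Gi}, and Braverman \cite{Br} read it as an equivariant volume in
the case of flag manifolds. Bend-and-break and the use of Frobenius are Mori's
\cite{Mo}. For the sharp degree bound in bend-and-break, and for free curves of
higher genus on Fano varieties, see Jovanovic, Lehmann and Riedl \cite{JLR}. Section
\ref{sec:split} is a Grauert--M\"ulich argument of the kind used by Lehmann and
Riedl \cite{LR}, with a gluing trick in the spirit of Koll\'ar \cite{Ko2}.

\section{Quantum periods and eigenvalues}
In this section we fix notation and recall how the quantum period gives an
eigenvalue. Throughout, $X$ is a complex Fano manifold of dimension $n\geq2$.
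Curve classes are taken modulo numerical equivalence, and we put
$d(\beta)=-K_X\cdot\beta$. There are finitely many effective classes of each degree.
The cone $\Mov(X)$ of movable curves is dual to the cone of pseudo-effective
divisors \cite{BDPP}.

A morphism $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. A
\emph{free class} is the class of a non-constant free morphism. We use the following
facts from \cite[II.3, II.7]{Ko}.
\begin{enumerate}
\item There is a countable union $\Sigma$ of proper closed subsets of $X$ such
that every morphism $\PP^1\to X$ through a point outside $\Sigma$ is free.
\item The deformations of a free morphism dominate $X$. A general one avoids any
given closed subset of codimension at least two.
\item A tree of free rational curves can be smoothed to a free rational curve. In
particular a sum of free classes is free.
\end{enumerate}
A free class has degree at least $2$. Hence the union $B$ of all rational curves of
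degree $1$ is a closed subset of $X$ contained in $\Sigma$.

\begin{definition}
For $d(\beta)\geq2$ put
$J_\beta=\langle\psi^{d(\beta)-2}\,\pt\rangle_{0,1,\beta}$, and put $J_\beta=0$ if
$d(\beta)=1$. For $\omega\in H^2(X;\RR)$ define
$$G_\omega(t)=1+\sum_{\beta\neq0}J_\beta\,e^{-\omega\cdot\beta}\,t^{d(\beta)}
=\sum_{d\geq0} G_{\omega,d}\,t^d,\qquad
\kappa(\omega)=\limsup_{d\to\infty}|d!\,G_{\omega,d}|^{1/d}.$$
We write $\kappa=\kappa(0)$. We denote by $A_\omega$ small quantum multiplication by
$c_1(X)$ on $H^{\mathrm{even}}(X;\CC)$, where curves of class $\beta$ have weight
$e^{-\omega\cdot\beta}$.
\end{definition}

The next lemma is a standard property of the quantum differential equation; compare
\cite{GGI}.

\begin{lemma}\label{eigen}
The number $\kappa(\omega)$ is finite. If all $J_\beta\geq0$ and $\kappa(\omega)>0$,
then $\kappa(\omega)$ is an eigenvalue of $A_\omega$.
\end{lemma}
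\begin{proof}
Let $e_a$ and $e^a$ be dual bases of $H^{\mathrm{even}}(X;\CC)$. The series
$$s(t)=\pt+\sum_{\beta\neq0}\sum_{a,k}e^{-\omega\cdot\beta}\,t^{d(\beta)}
\langle\psi^k\pt,e_a\rangle_{0,2,\beta}\;e^a$$
satisfies $t s'=c_1*_t s$, where $*_t$ has the additional weight $t^{d(\beta)}$
\cite{Gi}. The string equation gives $\int_Xs=G_\omega$. Let $\delta$ act on
$H^{2p}(X)$ as multiplication by $p$, and put $u=t^\delta s=\sum_ku_kt^k$. Then
$tu'=\delta u+tA_\omega u$, that is, $(k-\delta)u_k=A_\omega u_{k-1}$. So the series
$\hat u(\lambda)=\sum_kk!\,u_k\lambda^{-k-1}$ converges for large $|\lambda|$, and
$$(A_\omega-\lambda)\,\hat u'=(1+\delta)\,\hat u .$$
Therefore $\hat u$ continues analytically along every path which avoids the
eigenvalues of $A_\omega$. The series
$$\int_X\hat u=\sum_d(d+n)!\,G_{\omega,d}\,\lambda^{-d-n-1}$$
converges for $|\lambda|>\kappa(\omega)$ and diverges for
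$|\lambda|<\kappa(\omega)$. Thus $\kappa(\omega)$ is finite. If the coefficients are
non-negative, then $\lambda=\kappa(\omega)$ is a singular point by Pringsheim's
theorem. Hence it is an eigenvalue.
\end{proof}

\section{Based quasimaps}
In this section we express $J_\beta$ as a volume, and we bound this volume from
below.

\subsection{The Euler bundle}
Choose very ample line bundles $H_1,\dots,H_\rho$ which form a basis of
$H^2(X;\QQ)$. Put $V_j=H^0(X,H_j)^*$, and embed $X$ in the product of the spaces of
lines $\PP(V_j)$. Let $\hat X\subset\prod_j(V_j\setminus0)$ be the preimage of $X$.

\begin{definition}
The \emph{Euler bundle} of $X$ is $\EE=T\hat X/(\CC^*)^\rho$.
\end{definition}

It is a subbundle of $\bigoplus_jV_j\otimes H_j$ of rank $r=n+\rho$, and there is an
exact sequence
\begin{equation}\label{euler}
0\to\OO^{\oplus\rho}\to\EE\to T_X\to0 .
\end{equation}
The components of the extension class form a basis of $H^1(X,\Omega^1_X)$. So
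$\EE$ does not depend on the $H_j$, up to isomorphism. If $f$ is free of degree $d$,
then by \eqref{euler}
$$f^*\EE\cong\bigoplus_{i=1}^r\OO(a_i),\qquad a_1\geq\dots\geq a_r\geq0,\qquad
\sum_ia_i=d.$$
We call $(a_i)$ the \emph{splitting type} of $f$.

\subsection{A dimension count}
Fix a point $x\notin\Sigma$ and a lift $\hat x=(\hat x_j)\in\hat X$. Let $\beta$ be
an effective class, and put $d=d(\beta)$ and $m_j=H_j\cdot\beta$. Let $\AAA_\beta$
be the affine space of tuples $P=(P_j)$, where $P_j(w)$ is a $V_j$-valued polynomial
of degree at most $m_j$ with $P_j(0)=\hat x_j$. The group $\CC^*$ acts by rescaling
$w$. The coefficients of $w^k$ are coordinates of weight $k$, and the only fixed
point is $P=\hat x$.

We call $P$ a \emph{based quasimap} if $P(w)\in\hat X$ for all but finitely many
$w$. It then defines a morphism $f_P:\PP^1\to X$ with $f_P(0)=x$. A \emph{base
point} of $P$ is a point $w\in\CC$ at which some $P_j$ vanishes.

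For a class $\gamma$, let $M_\gamma$ be the space of morphisms $f:\PP^1\to X$ of
class $\gamma$ with $f(0)=x$. They are all free, so $M_\gamma$ is empty or smooth of
dimension $d(\gamma)$. Each $f\in M_\beta$ lifts to a unique point of $\AAA_\beta$.
We denote by $Z_\beta$ the closure of $M_\beta$ in $\AAA_\beta$.

\begin{lemma}\label{dim}
For $0\leq d_0\leq d$, let $Q(d_0)\subset\AAA_\beta$ be the set of based quasimaps
$P$ such that $f_P$ has degree $d_0$, and such that at most $(d-d_0)/2$ base points
$w$ satisfy $f_P(w)\notin B$. Then $\dim Q(d_0)\leq(d+d_0)/2$.
\end{lemma}
\begin{proof}
The map $f_P$ moves in a space of dimension at most $d_0$. Given $f_P$, the quasimap
is determined by its base points and their multiplicities. The set $f_P^{-1}(B)$ is
finite, because $f_P(0)\notin B$. So at most $(d-d_0)/2$ parameters remain.
\end{proof}

We will always meet this condition in the following form. Suppose that for each base
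point $w_l$ of $P$ there is a non-constant tree of rational curves through
$f_P(w_l)$, of class $\gamma_l$, and that
\begin{equation}\label{budget}
\beta-[f_P]-\sum_l\gamma_l\quad\text{is effective or zero.}
\end{equation}
If $f_P(w_l)\notin B$, then $d(\gamma_l)\geq2$. Hence $P\in Q(d_0)$, where $d_0$ is
the degree of $f_P$.

\subsection{The volume}
For a closed $\CC^*$-invariant irreducible subvariety $Z\subset\AAA_\beta$ of
dimension $d$, put
$$\vol(Z)=\lim_{t\to1^-}(1-t)^d\sum_k\dim\CC[Z]_k\,t^k ,$$
and extend additively to unions of components. This is the equivariant multiplicity
of $Z$ at the fixed point \cite[\S4]{Bri}. That is,
$[Z]=\vol(Z)\,z^{-d}\,[\hat x]$ in the localized equivariant Chow group of
$\AAA_\beta$, where $z$ is the equivariant parameter, normalized so that the
coefficient of $w^k$ has tangent weight $kz$.

\begin{prop}\label{volume}
For $\beta\neq0$ we have $J_\beta=\vol(Z_\beta)$.
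\end{prop}
\begin{proof}
Both sides vanish if $d=1$. Let $d\geq2$, and consider the graph space
$\overline{\CM}_{0,0}(X\times\PP^1,(\beta,1))$. A point of it consists of a map
$f:\PP^1\to X$ and trees of rational curves, of classes $\gamma_l$, attached at
points $w_l\in\PP^1$. By \cite{Gi} there is an equivariant morphism to
$\prod_j\PP(V_j\otimes H^0(\OO(m_j)))$. It multiplies the $j$-th lift of $f$ by the
form which vanishes to order $H_j\cdot\gamma_l$ at $w_l$.

Let $\mathcal G$ be the preimage of $\AAA_\beta$. It consists of the stable maps
with no tree at $w=0$ and with $f(0)=x$, and it is proper over $\AAA_\beta$. The
refined Gysin pull-back along $\{x\}\hookrightarrow X$ gives an equivariant virtual
class of dimension $d$ on $\mathcal G$.

On the open subset $M_\beta\subset\mathcal G$ this class is the fundamental class,
because $H^1(f^*T_X(-0))=0$. By \eqref{budget} and Lemma \ref{dim}, the image of
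$\mathcal G\setminus M_\beta$ has dimension less than $d$. An equivariant class of
dimension $d$ on a scheme of dimension at most $d$ is a combination of its
$d$-dimensional components. Therefore the virtual class pushes forward to
$[Z_\beta]$.

We now apply virtual localization \cite{GP}. At a fixed point of $\mathcal G$ the
map $f$ is constant, and the whole class $\beta$ is carried by a tree at $w=\infty$.
So the fixed locus is the fiber over $x$ of the evaluation map of
$\overline{\CM}_{0,1}(X,\beta)$. Its virtual normal bundle has Euler class
$z(z-\psi)$, coming from the position and the smoothing of the node \cite{Gi}. Hence
$$\vol(Z_\beta)\,z^{-d}
=\Big\langle\frac{\pt}{z(z-\psi)}\Big\rangle_{0,1,\beta}=J_\beta\,z^{-d}.\qedhere$$
\end{proof}

\begin{prop}\label{lower}
If some $f\in M_\beta$ has splitting type $(a_i)$, then
$$J_\beta\ \geq\ \frac1{a_1!\cdots a_r!}.$$
\end{prop}
\begin{proof}
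Let $Z$ be the component of $Z_\beta$ through $f$. By \eqref{euler}, its tangent
space at $f$ is
$$H^0(f^*T_X(-0))\cong H^0(f^*\EE(-0))\subset
\bigoplus_jV_j\otimes H^0(\OO(m_j)).$$
The differentials of the coordinates of weight at most $k$ cut out the subspace of
sections which vanish to order $k+1$ at $0$. Since $f^*\EE$ is a subbundle, this
subspace is $H^0(f^*\EE(-(k+1)\cdot0))$, of dimension $\sum_i\max(a_i-k,0)$.

So we can choose $\#\{i:a_i\geq k\}$ coordinates of weight $k$, for each $k\geq1$,
such that the $d$ chosen functions have independent differentials at $f$. They
generate a graded polynomial subring of $\CC[Z]$. The Hilbert series of $\CC[Z]$
therefore dominates $\prod_i\prod_{k=1}^{a_i}(1-t^k)^{-1}$ term by term. This gives
$\vol(Z)\geq1/\prod_ia_i!$, and the other components have positive volume.
\end{proof}

The invariant $J_\beta$ does not depend on $x$, and multinomial coefficients are at
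least $1$. So we obtain the following.

\begin{corollary}\label{support}
If $\beta$ is a free class, then $d(\beta)!\,J_\beta\geq1$. For every other class
$\beta\neq0$ we have $J_\beta=0$.
\end{corollary}

\section{Free rational curves in the movable cone}
In this section we prove that there are free classes in every direction of the
interior of $\Mov(X)$. We first turn a curve of genus $g$ into a free rational curve,
with a loss which depends only on $g$. Then we produce curves of fixed genus and of
arbitrarily large class.

\subsection{The asymptotic cone of a space of based maps}

\begin{prop}\label{break}
Let $C$ be a smooth connected projective curve of genus $g$ with a point $c$. Let
$f:C\to X$ be a morphism of class $\beta$ with $H^1(C,f^*T_X(-c))=0$. Then there is a
class $\beta_0$, which is free or zero, such that $\beta-\beta_0$ is effective or
zero and
$$d(\beta-\beta_0)\ \leq\ 2(n+\rho)g .$$
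\end{prop}
\begin{proof}
Put $d=d(\beta)$. Evaluation at $c$ is smooth at $f$. After a deformation we may
therefore assume that $x=f(c)\notin\Sigma$. The space of maps $C\to X$ which send
$c$ to $x$ has dimension $d-ng$ at $f$. Put $\mathcal L_j=f^*H_j$. Fixing the
isomorphism classes of these $\rho$ line bundles imposes at most $\rho g$
conditions. We obtain an irreducible variety $Y$ of maps $h:C\to X$ with $h(c)=x$ and
$h^*H_j\cong\mathcal L_j$, such that
\begin{equation}\label{dimY}
\dim Y\geq d-(n+\rho)g .
\end{equation}

Choose a local coordinate $u$ centered at $c$, and trivialize each $\mathcal L_j$
near $c$. Choose a basis of $H^0(C,\mathcal L_j)$ of the form
$$s_{j,k}=u^k+O(u^{k+1}),\qquad k\in S_j\subset\{0,1,\dots,m_j\}.$$
Each $h\in Y$ has a unique lift $F_j=\sum_{k\in S_j}b_{j,k}\,s_{j,k}$ with
$b_{j,k}\in V_j$ and $b_{j,0}=\hat x_j$. We define an injective morphism
$Y\to\AAA_\beta$ by
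$$h\mapsto P^h,\qquad P^h_j(w)=\sum_{k\in S_j}b_{j,k}\,w^k .$$
In general $P^h$ is not a quasimap to $X$. Let $\mathcal Y\subset\CC\times\AAA_\beta$
be the closure of
$$\{(\lambda,P^h(\lambda w)):\ \lambda\in\CC^*,\ h\in Y\},$$
and let $Y_0$ be its fiber over $\lambda=0$. The variety $\mathcal Y$ is irreducible
of dimension $\dim Y+1$. The fiber $Y_0$ is not empty, since it contains $\hat x$.
Hence $\dim Y_0=\dim Y$.

We claim that every $P\in Y_0$ is a based quasimap which satisfies \eqref{budget}.
By curve selection there are a pointed smooth curve germ $(\Delta,0)$, a function
$\lambda(t)$ which vanishes only at $t=0$, and an algebraic family $h_t\in Y$ for
$t\neq0$, such that $P^{h_t}(\lambda(t)w)\to P(w)$ as $t\to0$. Let $F_{t,j}$ be the
lifts of $h_t$. The coefficients $\lambda(t)^kb_{j,k}(t)$ are regular at $t=0$, and
$\lambda^{-k}s_{j,k}(\lambda w)=w^k+O(\lambda)$. So the function
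$$\widetilde F_j(w,t)=F_{t,j}(\lambda(t)w)$$
is holomorphic near $\CC\times\{0\}$, and $\widetilde F_j(w,0)=P_j(w)$. For $t\neq0$
the tuple $\widetilde F$ takes values in $\hat X$. Hence $P$ is a based quasimap.

Blow up the ideal $(u,\lambda(t))$ in $C\times\Delta$. Then $(w,t)$, with
$u=\lambda(t)w$, is a chart of the blow-up. Resolve the singularities, which lie
outside this chart, and the indeterminacies of the rational map to $X$. The central
fiber of the resulting surface maps to an effective cycle of class $\beta$. One
component of it is the strict transform $R$ of the line $\{t=0\}$, and $R$ is mapped
by $f_P$.

Let $w_l$ be a base point of $P$, say $P_j(w_l)=0$. Then $(w_l,0)$ is an isolated
zero of $\widetilde F_j$, and so it is a point of indeterminacy. The exceptional
curves over it form a tree of rational curves which is not contracted, and which meets
$R$ at the point $w_l$. Its image passes through $f_P(w_l)$. Different base points
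give different trees. This proves the claim.

Thus $Y_0$ is covered by the finitely many sets $Q(d_0)$. By Lemma \ref{dim} and
\eqref{dimY}, there is some $P\in Y_0$ such that the degree $d_0$ of $f_P$ satisfies
$$\frac{d+d_0}2\ \geq\ d-(n+\rho)g .$$
The map $f_P$ passes through $x$, so it is free. We take $\beta_0=[f_P]$.
\end{proof}

\subsection{Curves of fixed genus}

\begin{lemma}\label{frob}
Let $f:C\to X$ be a morphism of class $\gamma$ from a smooth connected projective
curve of genus $g$, such that $f^*T_X$ is ample. Then for every sufficiently large
prime $p$ there are a pointed complex curve $(C_p,c_p)$ of genus $g$ and a morphism
$f_p:C_p\to X$ of class $p\gamma$ with $H^1(C_p,f_p^*T_X(-c_p))=0$.
\end{lemma}
\begin{proof}
Choose $c\in C$ and $k\geq1$ such that $\operatorname{Sym}^k(f^*T_X)(-c)$ is globally
generated. Spread out $X,H_j,C,c,f$ over a finitely generated subring $A\subset\CC$
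which is smooth over $\ZZ$, so that smoothness and global generation hold on all
fibers. For large $p$ there is a quotient $A\to\mathbb F$ onto a finite field of
characteristic $p$.

Let $\Phi:C'\to C_{\mathbb F}$ be the Frobenius morphism of degree $p$ from the
appropriate twist $C'$, which has genus $g$. Let $c'$ be the point over $c$, and put
$h=f_{\mathbb F}\circ\Phi$. Suppose that $H^1(h^*T_X(-c'))\neq0$. By Serre duality
there is a non-zero map $h^*T_X\to K_{C'}(c')$. Its image is a quotient line bundle
$N$ of degree at most $2g-1$. But $N^k\otimes\Phi^*\OO(-c)$ is globally generated, so
$k\deg N\geq p$. Hence $H^1(h^*T_X(-c'))=0$ as soon as $p>k(2g-1)$.

Lift $(C',c')$ to the ring $W(\mathbb F)$ of Witt vectors. The lifts
$A\to W(\mathbb F)$ of $A\to\mathbb F$ form a $p$-adic polydisc, and each non-zero
element of the countable ring $A$ vanishes on a nowhere dense subset of it. By
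Baire's theorem we can choose an injective lift. Since $H^1(h^*T_X)=0$, the scheme of
morphisms is smooth over $W(\mathbb F)$ at $h$, so $h$ lifts as well. Finally embed
$W(\mathbb F)$ in $\CC$, extending the inclusion of $A$. The degrees of the $H_j$ and
the vanishing of $H^1$ pass to the generic fiber.
\end{proof}

For the next lemma we use three known results.
\begin{enumerate}
\item[(a)] $X$ is a Mori dream space \cite{BCHM,HK}. Its pseudo-effective cone is
spanned by finitely many effective divisors, and it is a finite union of polyhedral
chambers. For each chamber there are a small $\QQ$-factorial modification
$\varphi:X\dashrightarrow X'$ and a birational morphism $\pi:X'\to X''$ of
$\QQ$-factorial projective varieties with the following property. For $L$ in the
interior of the chamber, $L''=\pi_*\varphi_*L$ is ample, and the volume of $L$ is
$(L'')^n$.
\item[(b)] Since $-K_X$ is nef, every non-zero torsion-free quotient $Q$ of $T_X$
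satisfies $c_1(Q)\cdot\alpha\geq0$ for all $\alpha\in\Mov(X)$ \cite{Ou}.
\item[(c)] On a normal polarized projective variety, the Harder--Narasimhan
filtration of a torsion-free sheaf restricts to the Harder--Narasimhan filtration on
a general complete intersection curve of sufficiently high degree \cite{MR,Fl}.
\end{enumerate}

\begin{lemma}\label{curve}
If $D\in H^2(X;\RR)$ is not pseudo-effective, then there is a smooth connected
projective curve $C\subset X$ such that $D\cdot C<0$ and $T_X|_C$ is ample.
\end{lemma}
\begin{proof}
Let $H$ be a general ample class. The volume of $H+sD$ is continuous in $s$. It is
positive for $s=0$ and zero for large $s$. So its derivative is negative at some point
$L=H+sD$ in the interior of a chamber. In the notation of (a), this says that
$(\pi^*L'')^{n-1}\cdot\varphi_*D<0$. We perturb the nef class $\pi^*L''$ and obtain an
ample divisor $H'$ on $X'$ with $(H')^{n-1}\cdot\varphi_*D<0$.

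Let $Q$ be a non-zero torsion-free quotient of $T_X$. Its first Chern class is
pseudo-effective by (b). It is not zero, because $X$ is rationally connected
\cite[V.2]{Ko} and $Q$ has positive degree on a general very free rational curve. By
(a) it is a positive combination of effective divisors, so that
$(H')^{n-1}\cdot\varphi_*c_1(Q)>0$. Since $\varphi$ is an isomorphism in codimension
one, all Harder--Narasimhan slopes of $T_{X'}$ with respect to $H'$ are positive.

Let $C$ be a general complete intersection curve for high multiples of $H'$. It lies
in the open set where $\varphi$ is an isomorphism, and $D\cdot C<0$. By (c), all
Harder--Narasimhan slopes of $T_X|_C$ are positive. Hence $T_X|_C$ is ample.
\end{proof}

\begin{theorem}\label{cone}
Let $X$ be a Fano manifold. The closed convex cone spanned by the classes of free
rational curves is $\Mov(X)$. Every rational class in the interior of $\Mov(X)$ has a
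positive multiple which is the class of a free rational curve.
\end{theorem}
\begin{proof}
Free classes are movable. By duality it suffices to show that a class $D$ which is not
pseudo-effective is negative on some free class.

Take $C$ as in Lemma \ref{curve}, of genus $g$ and class $\gamma$. Apply Lemma
\ref{frob} and then Proposition \ref{break}. For every large prime $p$ we obtain a
free class $p\gamma-\epsilon_p$, where $\epsilon_p$ is effective or zero, of degree at
most $2(n+\rho)g$. There are only finitely many such classes $\epsilon_p$. Since
$D\cdot\gamma<0$, we have $D\cdot(p\gamma-\epsilon_p)<0$ for large $p$.

It follows that a rational class in the interior of $\Mov(X)$ is a non-negative
rational combination of free classes. Sums of free classes are free, and this gives
the second statement.
\end{proof}

\begin{corollary}
A class $D$ is pseudo-effective if and only if $D\cdot\beta\geq0$ whenever
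$J_\beta\neq0$. In particular, a symplectomorphism between two Fano manifolds, with
any K\"ahler forms, identifies their pseudo-effective cones.
\end{corollary}
\begin{proof}
Combine Theorem \ref{cone} with Corollary \ref{support}. The numbers $J_\beta$ are
symplectic invariants.
\end{proof}

\section{Splitting of the Euler bundle}\label{sec:split}
The bound of Proposition \ref{lower} is best when the splitting type is balanced. In
this section we find free curves which are as balanced as the stability of $\EE$
allows.

Let $\alpha$ be a rational class in the interior of $\Mov(X)$ with $d(\alpha)=1$. The
bundle $\EE$ has a Harder--Narasimhan filtration with respect to $\alpha$ \cite{GKP}.
We list its slopes as
$$p_1\geq p_2\geq\dots\geq p_r,\qquad \sum_ip_i=1,$$
where each slope is repeated according to the rank of its graded piece. Every subsheaf
$\CS\subset\EE$ of rank $k$ satisfies
\begin{equation}\label{HN}
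c_1(\CS)\cdot\alpha\leq p_1+\dots+p_k .
\end{equation}
We also have $p_r\geq0$. Indeed, by Theorem \ref{cone} a multiple of $\alpha$ is
represented by a free curve $f$. A general such curve avoids the singular set of the
last graded piece, and that piece restricts to a quotient of the nef bundle $f^*\EE$.

\begin{lemma}\label{connected}
Let $\beta$ be a free class. For some $e\geq1$ there is a component $M$ of the space
of free morphisms of class $e\beta$ such that the map $M\to X$, $f\mapsto f(0)$, has
irreducible general fibers.
\end{lemma}
\begin{proof}
Let $\CM(\gamma)\subset\overline{\CM}_{0,1}(X,\gamma)$ be the open substack of stable
maps which are free on every component. It is smooth, its evaluation map is smooth, and
the maps with smooth domain are dense in it. Let $R$ be a connected component of
$\CM(\beta)$. Over a dense open set $U\subset X$, the connected components of the
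fibers of $R\to X$ form a connected finite \'etale cover of $U$. Let $e$ be its
degree. If $e=1$, put $R'=R$.

Let $e\geq2$. For $y\in U$, consider the stable maps which consist of a constant
component at $y$, carrying the marked point, and of $e$ teeth, one from each component
of the fiber $R_y$. They form a connected subset $K_y$ of the fiber of $\CM(e\beta)$
over $y$. Pass to a connected cover of $U$ over which the $e$ components can be
labelled. This shows that the union of the $K_y$ is irreducible. So it lies in one
connected component $R'$ of $\CM(e\beta)$. After shrinking $U$, the components of the
fibers of $R'\to X$ again form a connected finite \'etale cover of $U$. The rule which
selects the component containing $K_y$ is a section of this cover. Hence the cover has
degree one.

In both cases the general fibers of $R'\to X$ are smooth and connected. We take for $M$
the space of parametrized maps which represent points of $R'$, with marked point $0$.
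The group $\operatorname{Aut}(\PP^1,0)$ is connected, so $M$ has the required property.
\end{proof}

\begin{lemma}\label{GM}
Let $M$ be as in Lemma \ref{connected}, of class $\gamma=e\beta$, and let $(a_i)$ be
the splitting type of its general member. If $a_k-a_{k+1}\geq2$, then there is a
subsheaf $\CS\subset\EE$ of rank $k$ with $c_1(\CS)\cdot\gamma=a_1+\dots+a_k$.
\end{lemma}
\begin{proof}
Let $M^\circ\subset M$ be the open set where the splitting type is $(a_i)$, and let
$\mathrm{ev}:M^\circ\times\PP^1\to X$ be the evaluation map. The first $k$ summands
form a subbundle $S\subset\mathrm{ev}^*\EE$. Let $Q$ be the quotient.

Let $K$ be the relative tangent bundle of the map
$M^\circ\times\PP^1\to X\times\PP^1$. Along the fibers of this map $\mathrm{ev}^*\EE$
is canonically trivial, so differentiating $S$ gives a bundle map
$K\to\operatorname{Hom}(S,Q)$. On $\{f\}\times\PP^1$ the bundle $K$ is the kernel of
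$H^0(f^*T_X)\otimes\OO\to f^*T_X$, which is a sum of copies of $\OO(-1)$. All summands
of $\operatorname{Hom}(S,Q)$ have degree at most $-2$. So the bundle map vanishes.

The general fibers of $f\mapsto f(0)$ are irreducible. Hence the subspace
$S_{(f,0)}\subset\EE_{f(0)}$ depends only on $f(0)$, when this point is general. These
subspaces define a saturated subsheaf $\CS\subset\EE$, which is a subbundle outside a
set of codimension at least two. A general $f$ avoids that set. Since $M^\circ$ and $S$
are invariant under reparametrization, the subbundles $f^*\CS$ and $S$ of $f^*\EE$
agree at the general point of $\PP^1$. So they are equal.
\end{proof}

\begin{prop}\label{balanced}
For arbitrarily large $d$ there is a free morphism $f$ of class $d\alpha$, with
$f(0)\notin\Sigma$, whose splitting type satisfies
$$a_1+\dots+a_k\ \leq\ d\,(p_1+\dots+p_k)+r^2\qquad(1\leq k\leq r).$$
\end{prop}
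\begin{proof}
By Theorem \ref{cone}, arbitrarily large multiples of $\alpha$ are free classes. Apply
Lemma \ref{connected} to one of them, and take a very general $f\in M$. Call $k$ a
break if $k=0$, or $k=r$, or $a_k-a_{k+1}\geq2$. At a break the inequality holds
without the term $r^2$, by Lemma \ref{GM} and \eqref{HN}. Between two consecutive
breaks the $a_i$ differ from each other by at most $r$. So the left side is within
$r^2$ of its linear interpolation, while $p_1+\dots+p_k$ is concave in $k$.
\end{proof}

\section{Critical values}
We now combine the previous sections. By Corollary \ref{support} all $J_\beta$ are
non-negative. Applying that corollary to the multiples of a free class $\beta$, we get
\begin{equation}\label{easy}
\kappa(\omega)\ \geq\ e^{-\omega\cdot\beta/d(\beta)}\ >\ 0 .
\end{equation}
So by Lemma \ref{eigen}, $\kappa(\omega)$ is an eigenvalue of $A_\omega$ for every
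$\omega\in H^2(X;\RR)$.

Let $\Lambda$ be the Novikov field of series $\sum_ic_iT^{e_i}$, with $c_i\in\CC$ and
real exponents $e_i\to\infty$. It is algebraically closed, and the valuation
$\operatorname{val}$ of a series is its smallest exponent.

\begin{theorem}\label{valuation}
Let $X$ be a Fano manifold with a K\"ahler class $\omega$, and give curves of class
$\beta$ the weight $T^{\omega\cdot\beta}$. Then quantum multiplication by $c_1(X)$ on
$H^{\mathrm{even}}(X;\Lambda)$ has an eigenvalue of valuation
$$\tau(\omega)=\max\{t\in\RR:\ \omega+tK_X\ \text{is pseudo-effective}\}.$$
\end{theorem}
\begin{proof}
Put $\tau=\tau(\omega)$. By duality, $\tau$ is the minimum of $\omega\cdot\alpha$ over
the classes $\alpha\in\Mov(X)$ with $d(\alpha)=1$. By Theorem \ref{cone} it is also the
infimum of $\omega\cdot\beta/d(\beta)$ over the free classes. Only free classes
contribute to the quantum period. Together with \eqref{easy}, this gives
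$$e^{-s\tau}\ \leq\ \kappa(s\omega)\ \leq\ \kappa(0)\,e^{-s\tau}\qquad(s\geq0).$$

Let $\sum_k\chi_k(T)\lambda^k$ be the characteristic polynomial over $\Lambda$. Since
$X$ is Fano, each $\chi_k$ is a finite sum, and the substitution $T=e^{-s}$ gives the
characteristic polynomial of $A_{s\omega}$. Hence
$$\sum_k\chi_k(e^{-s})\,\kappa(s\omega)^k=0\qquad(s\geq0).$$
Suppose that the minimum of $\operatorname{val}(\chi_k)+k\tau$ were attained for only
one $k$. Then that term would dominate the sum as $s\to\infty$, which is impossible. So
the minimum is attained at least twice. By the Newton polygon, some root in $\Lambda$
has valuation $\tau$.
\end{proof}

\begin{theorem}\label{entropy}
Let $X$ be a Fano manifold, and let $\alpha$ be a rational class in the interior of
$\Mov(X)$ with $d(\alpha)=1$. Let $p_1,\dots,p_{n+\rho}$ be the Harder--Narasimhan
slopes of the Euler bundle with respect to $\alpha$. Then for every
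$\omega\in H^2(X;\RR)$, the eigenvalue $\kappa(\omega)$ of $A_\omega$ satisfies
$$\kappa(\omega)\ \geq\ e^{-\omega\cdot\alpha}\prod_{i=1}^{n+\rho}p_i^{-p_i},$$
with the convention $0^0=1$.
\end{theorem}
\begin{proof}
Take the curves of Proposition \ref{balanced} along a sequence $d\to\infty$, chosen so
that $a_i/d$ converges to some $q_i$ for each $i$. By Proposition \ref{lower} and
Corollary \ref{support},
$$d!\,G_{\omega,d}\ \geq\ e^{-d\,\omega\cdot\alpha}\,\frac{d!}{a_1!\cdots a_r!}.$$
Stirling's formula gives
$\kappa(\omega)\geq e^{-\omega\cdot\alpha}\prod_iq_i^{-q_i}$. The decreasing sequences
$(q_i)$ and $(p_i)$ both have sum $1$, and $q_1+\dots+q_k\leq p_1+\dots+p_k$ for all
$k$. Since $t\log t$ is convex, Karamata's inequality gives
$\sum_iq_i\log q_i\leq\sum_ip_i\log p_i$.
\end{proof}

The \emph{canonical extension} of $X$ is the extension
$0\to\OO\to\EE_0\to T_X\to0$ with class $c_1(X)$. If $X$ is K-semistable, then $\EE_0$
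is slope semistable with respect to $-K_X$. This is due to Tian \cite{Ti} for
K\"ahler--Einstein manifolds, and to Li \cite{Li} in the K-semistable case.

\begin{theorem}\label{galkin}
Let $X$ be a K-semistable Fano manifold of dimension $n$, or more generally a Fano
manifold whose canonical extension is semistable with respect to $-K_X$. Then quantum
multiplication by $c_1(X)$, with all quantum parameters equal to $1$, has a real
eigenvalue
$$\kappa\ \geq\ n+1 .$$
The inequality is strict if $\rho\geq2$.
\end{theorem}
\begin{proof}
Take $\alpha=(-K_X)^{n-1}/(-K_X)^n$. It is positive on every non-zero effective
divisor, so it lies in the interior of $\Mov(X)$. The slope of $\EE_0$ is $1/(n+1)$.

Complete $c_1(X)$ to a basis $c_1(X),\eta_2,\dots,\eta_\rho$ of $H^1(X,\Omega_X^1)$.
Then \eqref{euler} gives an exact sequence
\begin{equation}\label{two}
0\to\OO^{\oplus(\rho-1)}\to\EE\to\EE_0\to0 ,
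\end{equation}
whose class consists of the images of the $\eta_i$ in $H^1(X,\EE_0^*)$. Let
$\CS\subset\EE$ be a subsheaf, with image $\CS'\subset\EE_0$. A subsheaf of a trivial
bundle has non-positive degree, so
\begin{equation}\label{sub}
c_1(\CS)\cdot\alpha\ \leq\ c_1(\CS')\cdot\alpha\ \leq\
\frac{\operatorname{rank}\CS'}{n+1}.
\end{equation}
Hence $p_1\leq1/(n+1)$, and Theorem \ref{entropy} gives
$$\kappa\ \geq\ \prod_ip_i^{-p_i}\ \geq\ \frac1{p_1}\ \geq\ n+1 .$$

Suppose that $\kappa=n+1$. Then every non-zero $p_i$ equals $1/(n+1)$. So $\EE$ has a
subsheaf $\CS$ of rank $n+1$ and degree $1$. By \eqref{sub} it maps injectively to
$\EE_0$, and its image has the same rank and degree as $\EE_0$. Thus $\CS\to\EE_0$ is an
isomorphism outside a set of codimension at least two. By Hartogs' theorem the sequence
\eqref{two} splits. But the kernel of $H^1(X,\Omega_X^1)\to H^1(X,\EE_0^*)$ is spanned
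by $c_1(X)$. Therefore $\rho=1$.
\end{proof}

\section{Examples}

\subsection{Toric Fano manifolds}
Here $\EE=\bigoplus_i\OO(D_i)$, and the slopes are the numbers $D_i\cdot\alpha$. The
classes $\alpha\in\Mov(X)$ with $d(\alpha)=1$ correspond to the probability vectors
$(p_i)$ with $\sum_ip_iv_i=0$. Givental's formula \cite{Gi2} reads
$J_\beta=1/\prod_i(D_i\cdot\beta)!$ for movable $\beta$. So Proposition \ref{lower} is
an equality.

Write $\omega=\sum_i\ell_iD_i$ and $W=\sum_ie^{-\ell_i}y^{v_i}$. Stirling's formula and
the weighted inequality of arithmetic and geometric means give
$$\kappa(\omega)=\sup_\alpha\ e^{-\omega\cdot\alpha}\prod_ip_i^{-p_i}
=\min_{y\in\RR_{>0}^n}W(y).$$
Thus Theorem \ref{entropy} recovers the conifold value exactly. At the conifold point,
$p_i$ is the share of the $i$-th disc in $W$. The Hessian there is
$\kappa(\omega)\sum_ip_i\,v_i\otimes v_i$, which is the quadratic form of the Clifford
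algebra in \cite{C}. The class $\omega+tK_X$ is pseudo-effective exactly when the
polytope $\{u:\ell_i(u)\geq t\text{ for all }i\}$ is not empty. This explains the
formula for $\tau(\omega)$ in the introduction.

For $\PP^n$ we have $\kappa=n+1$, so Theorem \ref{galkin} is sharp. The examples of
\cite{HKLS} show that its stability hypothesis cannot be dropped.

\subsection{Quadrics}
For the quadric of dimension $n\geq3$ and curves of degree $m$ one has
$J_\beta=(2m)!/(m!)^{n+2}$ \cite{Gi}. Hence
$$\kappa=n\cdot4^{1/n}=n+\log4+O(1/n),$$
while Theorem \ref{galkin} gives $n+1$. The ratio of the two tends to $1$ as
$n\to\infty$.

\subsection{Monotone Lagrangian tori}
Let $L$ be any monotone Lagrangian torus in a Fano manifold $X$, with disc potential
$W_L$. By \cite[Theorem 1.1]{To}, the constant term of $W_L^d$ is $d!\,G_{0,d}$ for all
$d\geq2$. So the maximum of $|W_L|$ over the unitary local systems is at least
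$\kappa$, and so is the sum of the absolute values of its coefficients. Suppose that $X$
is K-semistable. Then, for a generic almost complex structure, at least $n+1$
holomorphic discs of Maslov index two pass through a generic point of $L$. If
$\rho\geq2$, there are at least $n+2$.

\end{document}
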